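\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Polynomial integrals, holomorphic discs and density]{Polynomial integrals of geodesic flows, holomorphic discs and density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kruglikov and Matveev proved that the geodesic flow of a generic metric has no non-trivial first integral polynomial in the momenta, even locally. We show that in dimension two the exceptional metrics are nevertheless locally dense. Every point of a smooth Riemannian surface has a neighbourhood on which the metric is a $C^\infty$ limit of conformally equivalent metrics with such an integral. The neighbourhood is fixed throughout the approximation, and no analyticity is assumed. As a consequence, at every sufficiently high energy, a smooth potential on a closed disc is a limit of potentials with a polynomial integral on that energy level. The proof encodes a metric by a Lagrangian surface in a complex symplectic surface, where a single real Hamilton--Jacobi equation produces polynomial integrals of any size.
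\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and historical background}
A \emph{polynomial integral} of a Riemannian metric $g$ is a function on the cotangent bundle which is a homogeneous polynomial in the momenta and is constant along the geodesic flow. It is \emph{non-trivial} if it is not a function of the Hamiltonian. We call a metric on a surface \emph{polynomially integrable} if it has a non-trivial polynomial integral. The study of these metrics goes back to the nineteenth century \cite{Darboux}. In degrees one and two they are, near generic points, the metrics of revolution and the Liouville metrics. In higher degree two general facts are known.

\medskip
\noindent\emph{Existence in each degree.} The equations for a metric together with an integral of given degree reduce to a quasilinear first-order system. Local solutions are provided by the Cauchy--Kowalevski theorem \cite{Kozlov,Ten}. Bialy and Mironov \cite{BM} proved that the system is semi-Hamiltonian, and Pavlov and Tsarev \cite{PT} studied it by the generalised hodograph method. Kiyohara \cite{Kiyohara} constructed examples of every degree on the sphere.

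\medskip
\noindent\emph{Generic non-existence.} Kruglikov and Matveev \cite{KM} proved that, for each $d$, the metrics on a disc with a non-trivial integral of degree $d$ form a nowhere dense set in the $C^\infty$ topology. Hence the polynomially integrable metrics form a meagre set.

\subsection{Beyond a fixed degree}
These results do not determine the closure of the set of polynomially integrable metrics. They leave open the following question.

\medskip
\noindent\textbf{Density problem.} \emph{Can an arbitrary metric on a surface be made polynomially integrable, on a fixed neighbourhood of a point, by an arbitrarily small smooth perturbation?}
\medskip

A negative answer would mean that there is a stable local obstruction to integrability in all degrees at once. To our knowledge the question has not been answered before. The difficulty is that the degree must in general tend to infinity. The quasilinear systems then grow in size and need not be hyperbolic, and the Cauchy--Kowalevski theorem does not provide a common domain for their solutions.

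\subsection{The geometric reformulation}
We avoid these systems by working on the space of geodesics. We realise it as a surface $G$ in
\[
Y=(\C/2\pi\Z)\times\C,\qquad\text{with coordinates }(q,p),
\]
on which the holomorphic form $\Upsilon=dq\wedge dp$ is real. Points of the original surface become holomorphic discs with boundary on $G$, punctured at $e^{iq}=0$. Nearby surfaces of the same kind define nearby metrics. If a polynomial in $e^{iq},e^{-iq},p$ is real on such a surface, then the corresponding metric has a polynomial integral. So we choose the polynomial first, almost real on $G$, and then move $G$ until it is exactly real.

The correspondence between metrics and Lagrangian surfaces through holomorphic discs is an idea of LeBrun and Mason \cite{LM1,LM2}, who developed it for Zoll metrics. For surfaces with boundary the underlying complex surface is the transport twistor space of Bohr and Paternain \cite{BP}. Maps from this space to $\C^2$, like the one in Proposition~\ref{prop:pair}, were constructed by Bohr, Monard and Paternain \cite{BMP}, building on work of Pestov and Uhlmann \cite{PU}. We prove the form of the correspondence that we need.

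\subsection{Main results}
Let $D_r=\{z\in\C:|z|\le r\}$.

\begin{theorem}\label{thm:main}
There is a neighbourhood $\mathcal U$ of $0$ in $C^\infty(D_1,\R)$ with the following property. For every $\sigma\in\mathcal U$ there is a sequence $\sigma_j\to\sigma$ in $C^\infty(D_1,\R)$ such that each metric $e^{2\sigma_j}|dz|^2$ has a polynomial integral of odd degree with coefficients in $C^\infty(D_1,\R)$. The differentials of this integral and of the Hamiltonian are independent at every non-zero covector.
\end{theorem}

This answers the density problem affirmatively.

\begin{corollary}\label{cor:local}
Every point of a smooth Riemannian surface $(M,g)$ has a compact neighbourhood on which $g$ is a $C^\infty$ limit of polynomially integrable metrics conformal to $g$.
\end{corollary}

Since the conformal class is preserved, the theorem also applies to integrals on one energy level, the conditional integrals of Birkhoff \cite{Birkhoff}.

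\begin{corollary}\label{cor:potential}
Let $V$ be a smooth real function on a closed Euclidean disc. For every sufficiently large $E$ there are potentials $V_j\to V$ in $C^\infty$ on this disc such that the flow of $\frac12|\mathbf p|^2+V_j$ on the energy level $E$ has a first integral which is polynomial in $\mathbf p$ and has no critical points on that level.
\end{corollary}

Some localisation is necessary, since a closed surface of genus at least two carries no polynomially integrable metric \cite{Kolokoltsov}.

\medskip
\noindent\textbf{Remarks on notation.} We write $\T=\{|\mu|=1\}$, with $\mu=e^{i\theta}$, and
\[
S_r=D_r\times\T,\qquad Z_r=D_r\times\{|\mu|\le1\},\qquad A_r=(\R/2\pi\Z)\times[-r,r].
\]
Functions on $S_r$ or $Z_r$ are called even or odd with respect to $\mu\mapsto-\mu$. Using a continuous linear extension operator, we regard $\sigma$ as a smooth function on $\C$ supported in $D_2$. The words ``for small $\sigma$'' mean ``for $\sigma$ in a suitable $C^\infty$ neighbourhood of $0$''. They are used finitely many times, and this defines $\mathcal U$. Convergence of functions is in $C^\infty$ unless stated otherwise.

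\section{Holomorphic first integrals}

\subsection{The geodesic vector field}
Let $g=e^{2\sigma}|dz|^2$, and identify $(z,\mu)\in\C\times\T$ with the unit vector $e^{-\sigma}\mu$ at $z$. The Liouville form and the geodesic vector field are
\begin{align}
\alpha&=\tfrac12e^{\sigma}(\mu^{-1}dz+\mu\,d\bar z),\label{eq:alpha}\\
X&=e^{-\sigma}\mu^{-1}\Xi,\qquad
\Xi=\mu^2\partial_z+\partial_{\bar z}-(\mu^2\sigma_z-\sigma_{\bar z})\,\mu\partial_\mu,\label{eq:X}
\end{align}
where $\mu\partial_\mu=-i\partial_\theta$ on $\T$. The field $X$ spans the kernel of $d\alpha$. A function $f$ is \emph{invariant} if $Xf=0$.

For small $\sigma$ we have $X\Re(z\bar\mu)\ge\frac12$ everywhere. Moreover $X|z|^2=2e^{-\sigma}\Re(z\bar\mu)$. Hence an orbit meeting $S_r$ does so in a single compact segment, which contains exactly one point of the form
\begin{equation}\label{eq:foot}
m(u)=(iu_2e^{iu_1},\,e^{iu_1}),\qquad u=(u_1,u_2)\in A_r .
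\end{equation}
This is the point of the geodesic at which $|z|$ is least.

\begin{definition}
We denote by $\cA_r$ the algebra of smooth invariant functions on $S_r$ whose Fourier series $f=\sum_kf_k(z)\mu^k$ has no terms with $k<0$.
\end{definition}

The algebra $\cA_r$ is closed in $C^\infty(S_r)$. Each $f\in\cA_r$ extends to a smooth function on $Z_r$, holomorphic in $\mu$, and the extension depends continuously on $f$. It satisfies $\Xi f=0$, because $\Xi f$ is holomorphic in $\mu$ and vanishes on $S_r$. In particular $f(z,0)$ is holomorphic in $z$.

\subsection{A pair of first integrals}
For $\sigma=0$ the functions $\mu$ and $z-\mu^2\bar z$ belong to $\cA_r$. To deform them we use the surjectivity theorem of Pestov and Uhlmann \cite{PU}. We recall its proof in order to control the dependence on $\sigma$.

\begin{lemma}\label{lem:PU}
For small $\sigma$ and every $k\in C^\infty(D_6)$ there is a smooth even invariant function $f$ on $S_6$ with $f_0=k$. It can be chosen so that $f\to0$ as $(\sigma,k)\to0$.
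\end{lemma}

\begin{proof}
For $n\in C_c^\infty(D_7)$ let $I_\sigma n(z,\mu)$ be the integral of $n$ over the geodesic through $(z,\mu)$. This function is smooth, even and invariant. Put $N_\sigma n=(I_\sigma n)_0$. For small $\sigma$ the disc $D_8$ is simple. We use the standard fact that $N_\sigma$ is then a pseudodifferential operator of order $-1$ with positive principal symbol, which depends continuously on the metric as an operator $H^s_{\rm comp}\to H^{s+1}_{\rm loc}$; see \cite{PU,SU} and \cite[Chapter~8]{PSU}. The operator $N_0$ is convolution with $1/(\pi|z|)$, and so it is positive definite.

Regard $D_8$ as a subset of a flat torus. Choose smooth real functions $\kappa_1,\kappa_2$ with $\kappa_1^2+\kappa_2^2=1$, where $\kappa_1=1$ on $D_6$ and $\kappa_1$ is supported in the interior of $D_7$. The operator
\[
T_\sigma=\kappa_1N_\sigma\kappa_1+\kappa_2(1-\Delta)^{-1/2}\kappa_2
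\]
is elliptic. Since $T_0$ is symmetric and positive definite, it is an isomorphism $H^s\to H^{s+1}$. For small $\sigma$ the same holds for $T_\sigma$ with $s=0$, and hence for all $s$ by ellipticity. Extend $k$ to the torus by a continuous linear operator and put $f=I_\sigma(\kappa_1T_\sigma^{-1}k)$. Then $f_0=k$ on $D_6$. The last assertion holds because $T_\sigma^{-1}\to T_0^{-1}$ in operator norm for each $s$.
\end{proof}

\begin{proposition}\label{prop:pair}
For small $\sigma$ there are an odd function $\xi\in\cA_6$ and an even function $w\in\cA_6$ such that $w(z,0)=z$ and, as $\sigma\to0$,
\begin{equation}\label{eq:limit}
\xi/\mu\to1,\qquad w\to z-\mu^2\bar z\qquad\text{on }Z_6 .
\end{equation}
\end{proposition}

\begin{proof}
Outside $D_2$ the geodesics are straight lines. Transporting the values of $z-\mu^2\bar z$ and of $\mu^2$ from the incoming end of each geodesic gives two smooth invariant functions. Their even parts are also invariant, since $\mu\mapsto-\mu$ reverses $X$, and they tend to $z-\mu^2\bar z$ and $\mu^2$ as $\sigma\to0$. By Lemma~\ref{lem:PU} we may correct them, keeping these properties, so that their zeroth Fourier coefficients on $D_6$ are exactly $z$ and $0$.

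If $f$ is even and invariant, then \eqref{eq:X} gives
\[
X\sum_{k\ge0}f_k\mu^k=e^{-\sigma}\mu^{-1}\partial_{\bar z}f_0 .
\]
Hence the parts with $k\ge0$ of our two functions belong to $\cA_6$. The first is $w$. The second has the form $\mu^2\zeta$, with $\zeta$ even, holomorphic in $\mu$ and tending to $1$. Put $\xi=\mu\sqrt\zeta$.
\end{proof}

\subsection{Differentiation with respect to the pair}
Write $\beta=(\xi,w)$ and $J=\xi_\mu w_z-\xi_zw_\mu$. By \eqref{eq:limit}, $J\to1$ on $Z_6$. For $f\in\cA_6$ define
\[
f_\xi=\frac{f_\mu w_z-f_zw_\mu}{J},\qquad f_w=\frac{\xi_\mu f_z-\xi_zf_\mu}{J}.
\]

\begin{lemma}\label{lem:diff}
For small $\sigma$ and $f\in\cA_6$ we have $f_\xi,f_w\in\cA_6$ and
\begin{equation}\label{eq:df}
df=f_\xi\,d\xi+f_w\,dw\qquad\text{on }Z_6 .
\end{equation}
Moreover, on $S_6$,
\begin{equation}\label{eq:h}
d\alpha=-\frac h2\,\frac{d\xi\wedge dw}{\xi^2},
\end{equation}
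where $h\in\cA_6$ is even and $h\to1$ as $\sigma\to0$.
\end{lemma}

\begin{proof}
The fields $\partial_\mu,\partial_z,\partial_{\bar\mu},\Xi$ form a complex frame on $Z_6$. The two sides of \eqref{eq:df} agree on the first two by Cramer's rule and vanish on the last two. The functions $f_\xi,f_w$ are holomorphic in $\mu$. Taking the Lie derivative of \eqref{eq:df} along $X$ gives $(Xf_\xi)\,d\xi+(Xf_w)\,dw=0$ on $S_6$, so they are invariant.

The forms $d\alpha$ and $\xi^{-2}d\xi\wedge dw$ on $S_6$ are closed, nowhere zero and annihilated by $X$. Therefore \eqref{eq:h} holds with an invariant factor $h$. Evaluation on $(\partial_\mu,\partial_z)$ gives $h=e^\sigma(\xi/\mu)^2/J$, which proves the remaining assertions.
\end{proof}

\section{The Lagrangian surface of a metric}

Our next goal is to remove the factor $h$ from \eqref{eq:h}.

\begin{theorem}\label{thm:darboux}
For small $\sigma$ there are an odd function $\xi\in\cA_5$ and an even function $w\in\cA_5$ which satisfy \eqref{eq:limit} on $Z_5$ and
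\begin{equation}\label{eq:darboux}
d\alpha=-\frac12\,\frac{d\xi\wedge dw}{\xi^2}\qquad\text{on }S_5 .
\end{equation}
\end{theorem}

We prove this in Subsections~\ref{ss:rays} and~\ref{ss:radial} by integrating along rays in $\C^2$. Until then, $\beta$ denotes the pair of Proposition~\ref{prop:pair}.

\subsection{Lifting rays}\label{ss:rays}
The map $\beta$ collapses the orbits in $S_6$, so some care is needed at the ends of the rays. Put $b(u)=\beta(m(u))$.

\begin{lemma}\label{lem:lift}
For small $\sigma$ there is a continuous map $\Gamma:[0,1]\times A_5\to Z_6$ such that:
\begin{enumerate}
\item $\beta(\Gamma(t,u))=t\,b(u)$ and $\Gamma(0,u)=(0,0)$;
\item for $t<1$, the point $\Gamma(t,u)$ is interior and $d\beta$ is invertible there;
\item $\Gamma(1,u)$ lies on the orbit of $m(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma=0$ write $\nu=e^{iu_1}$. Then $b(u)=(\nu,2iu_2\nu)$, the differential $d\beta$ is invertible where $|\mu|<1$, and a solution is
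\begin{equation}\label{eq:flatlift}
\Gamma(t,u)=\Bigl(\frac{2t}{1+t^2}\,iu_2\nu,\ t\nu\Bigr).
\end{equation}
For $t\le\frac34$ this solution persists for small $\sigma$ by the implicit function theorem. Its value at $t=0$ remains $(0,0)$, because $\beta(0,0)=(0,0)$.

For $t\ge\frac12$ we use coordinates $(u,\ell,\tau)$ adapted to the flow. Let $(z,\mu)$ be the image of $m(u)$ under the flow of $X$ for time $\ell$, and assign the coordinates $(u,\ell,\tau)$ to the point $(z,e^{-\tau}\mu)$, where $\tau\ge0$. Since $\beta$ is invariant on $S_6$,
\[
\beta=b(u)+\tau K(u,\ell,\tau),
\]
with $K$ smooth and depending continuously on $\sigma$. Put $s=1-t$. We look for a lift with coordinates $(u+sv,\ell,s\lambda)$, where $v\in\R^2$ and $\lambda>0$. After division by $s$, the equation $\beta=t\,b(u)$ becomes
\begin{equation}\label{eq:blowup}
\int_0^1db(u+rsv)\,v\,dr+\lambda K(u+sv,\ell,s\lambda)+b(u)=0 .
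\end{equation}
This equation is smooth up to $s=0$. For $\sigma=0$, formula \eqref{eq:flatlift} gives the solution
\[
v=\Bigl(0,-\frac{su_2}{1+t^2}\Bigr),\qquad \ell=0,\qquad\lambda=-\frac{\log(1-s)}s .
\]
At this solution the Jacobian of \eqref{eq:blowup} with respect to $(v,\lambda,\ell)$ is invertible for $s>0$, because $d\beta$ is. At $s=0$ we have $K(u,\ell,0)=(-\nu,2(\ell-iu_2)\nu)$, so the columns of the Jacobian are
\[
(i\nu,-2u_2\nu),\qquad(0,2i\nu),\qquad(-\nu,-2iu_2\nu),\qquad(0,2\nu).
\]
They are independent over $\R$. By compactness, the solution persists on $0\le s\le\frac12$, $u\in A_5$, with invertible Jacobian, for small $\sigma$. This gives (2) and (3). On $\frac12\le t\le\frac34$ both lifts are close to \eqref{eq:flatlift}, so they agree by local uniqueness.
\end{proof}

\subsection{Radial integration}\label{ss:radial}
For $f\in\cA_6$ and $t\in[0,1]$, let $f^t$ be the function on $S_5$ which equals $f(\Gamma(t,u))$ on the orbit of $m(u)$. Thus $f^0=f(0,0)$ and $f^1=f$.

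\begin{lemma}\label{lem:radial}
The map $t\mapsto f^t$ is continuous from $[0,1]$ to $\cA_5$, and
\begin{equation}\label{eq:radial}
df^t=t\bigl((f_\xi)^t\,d\xi+(f_w)^t\,dw\bigr),\qquad
\partial_tf^t=(f_\xi)^t\,\xi+(f_w)^t\,w .
\end{equation}
If $f$ is even, so is $f^t$. As $(\sigma,f)\to0$, we have $f^t\to0$ uniformly in $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:df}, near an interior point where $d\beta$ is invertible, $f$ is a holomorphic function of $\beta$, with partial derivatives $f_\xi$ and $f_w$. Let $\tilde f$ be the germ at $0\in\C^2$ obtained in this way at $(0,0)$. Let $\Omega$ be the set of $x\in\C^2$ such that $\tilde f$ continues analytically along the segment $[0,1]x$. This set is open and star-shaped, and the continuation is a holomorphic function on it. By Lemma~\ref{lem:lift}, for $t<1$ we have
\[
t\beta(S_5)\subset\Omega,\qquad f^t=\tilde f(t\xi,tw).
\]
This proves \eqref{eq:radial} for $t<1$. It also proves the assertion on parity, since for even $f$ the function $\tilde f$ is even in its first argument. For $t=1$ the first identity in \eqref{eq:radial} is \eqref{eq:df}, and the second follows by continuity.

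By iterating the first identity, we express each derivative of $f^t$ as a polynomial in $t$, the derivatives of $\beta$, and the functions $(f_{\xi\cdots\xi w\cdots w})^t$, linear in the latter. These functions are jointly continuous on $[0,1]\times S_5$, and they are bounded by the sup norms of $f_{\xi\cdots\xi w\cdots w}$ on $Z_6$. Hence $t\mapsto f^t$ is continuous into $C^\infty(S_5)$, and the last assertion holds.

It remains to show that $f^t\in\cA_5$. We use the classical fact that a holomorphic function on a star-shaped open set is a locally uniform limit of polynomials. Indeed, for $x$ in a compact subset of $\Omega$,
\[
\tilde f(x)=\frac1{2\pi i}\oint\frac{\tilde f(\tau x)}{1-\tau^{-1}}\,\frac{d\tau}\tau
\]
along a contour closely surrounding $[0,1]$. By Runge's theorem, $(1-\tau^{-1})^{-1}$ is a uniform limit of polynomials in $\tau^{-1}$ on this contour, and each power of $\tau^{-1}$ contributes a homogeneous Taylor polynomial of $\tilde f$. Thus for $t<1$ the function $f^t$ is a $C^\infty$ limit of polynomials in $\xi,w$, and so belongs to $\cA_5$.
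\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:darboux}]
Let $h$ be as in \eqref{eq:h}, let $c=h(0,0)$, and put
\[
L=\int_0^1\Bigl(\frac{h^t}c-1\Bigr)\frac{dt}t
=-\frac1c\int_0^1\bigl((h_\xi)^t\xi+(h_w)^tw\bigr)\log t\,dt .
\]
By Lemma~\ref{lem:radial}, $L$ is an even element of $\cA_5$, and $L\to0$ as $\sigma\to0$. By \eqref{eq:radial}, $dL=L_\xi\,d\xi+L_w\,dw$ with
\[
L_\xi=\frac1c\int_0^1(h_\xi)^t\,dt,\qquad L_w=\frac1c\int_0^1(h_w)^t\,dt,\qquad
\xi L_\xi+wL_w=\frac hc-1 .
\]
Set $\hat\xi=e^L\xi$ and $\hat w=c\,e^Lw$. Then
\[
\frac{d\hat\xi\wedge d\hat w}{\hat\xi^2}
=c\Bigl(\frac{d\xi}\xi+dL\Bigr)\wedge d\Bigl(\frac w\xi\Bigr)
=c\,(1+\xi L_\xi+wL_w)\frac{d\xi\wedge dw}{\xi^2}
=h\,\frac{d\xi\wedge dw}{\xi^2}.
\]
Thus $(\hat\xi,\hat w)$ has all the required properties.
\end{proof}

\subsection{The Lagrangian surface}\label{ss:graph}
From now on $\beta=(\xi,w)$ is the pair of Theorem~\ref{thm:darboux}. We identify $\C^*\times\C$ with $Y$ by
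\[
\xi=e^{iq},\qquad w=2ip\,e^{iq}.
\]
The right-hand side of \eqref{eq:darboux} is then $\beta^*\Upsilon$. The involution $(\xi,w)\mapsto(-\xi,w)$ becomes
\[
\iota(q,p)=(q+\pi,-p),\qquad\text{with }\iota^*\Upsilon=-\Upsilon .
\]
It also acts on $A_r\subset Y$. A function on $Y$ or on $A_r$ is called odd if $\iota$ changes its sign. A real surface in $Y$ is called \emph{Lagrangian} if $\Im\Upsilon$ vanishes on it.

For a graph $\{u+i\varphi(u):u\in A_r\}$, with $\varphi:A_r\to\R^2$, the Lagrangian condition is $\partial_1\varphi_1+\partial_2\varphi_2=0$. The integral $\oint\varphi_2\,du_1$ is then independent of $u_2$. If the graph is $\iota$-invariant, this integral is also odd in $u_2$, so it vanishes. Hence the $\iota$-invariant Lagrangian graphs are exactly the surfaces
\[
G(\psi)=\{u+i\varphi(u)\},\qquad\varphi=(\partial_2\psi,-\partial_1\psi),\qquad\psi\text{ real and odd}.
\]
The function $\psi$ is unique and depends continuously on $\varphi$.

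As $\sigma\to0$, the map $\beta\circ m:A_5\to Y$ tends to the inclusion. Its image $\beta(S_5)$ is $\iota$-invariant, and it is Lagrangian because $d\alpha$ is real. Therefore, for small $\sigma$, the part of $\beta(S_5)$ over $A_4$ is a graph $G(\psi_\sigma)$, and $\psi_\sigma\to0$ as $\sigma\to0$. We take $\sigma$ so small that $\beta(S_1)$ lies over the interior of $A_{3/2}$ and the Hessian of $\psi_\sigma$ has operator norm less than $\frac14$.

\section{From Lagrangian surfaces to metrics}

In this section $\sigma$ is small and fixed.

\begin{theorem}\label{thm:discs}
Let $\psi_j$ be smooth real odd functions with $\psi_j\to\psi_\sigma$ on $A_{3/2}$. For large $j$ there are real functions $\sigma_j\to\sigma$ on $D_1$ and smooth maps $\beta_j=(\xi_j,w_j):Z_1\to\C^2$, holomorphic in $\mu$, such that:
\begin{enumerate}
\item $\xi_j$ is odd, $w_j$ is even, and $\xi_j/\mu$ has no zeros;
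\item $\beta_j(S_1)\subset G(\psi_j)$;
\item $\beta_j^*\Upsilon=d\alpha_j$ on $S_1$, where $\alpha_j$ is the Liouville form of $e^{2\sigma_j}|dz|^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Part 1: deformation of the discs.} This is a nonlinear Riemann--Hilbert problem of the kind studied in \cite{Forstneric,LM1}. For each $z\in D_1$ we seek
\[
\xi_j=\xi e^{a},\qquad w_j=w+v,
\]
where $a,v$ are even holomorphic functions of $\mu$ with $\Im a(0)=0$ and $v(0)=0$. Let $\mathcal X_k$ be the real Banach space of such pairs of class $C^{k,1/2}$ on the closed disc. Let $\mathcal Y_k$ be the space of pairs of real $C^{k,1/2}$ functions on $\T$, the first even and the second odd. Write $x=(q,p)$ for the point of $Y$ given by $(\xi e^a,w+v)$ on $\T$, and $\varphi_j=(\partial_2\psi_j,-\partial_1\psi_j)$. Condition (2) reads
\[
R_j(a,v;z):=\Im x-\varphi_j(\Re x)=0 .
\]
Near $(a,v)=0$, the map $R_j$ is smooth from $\mathcal X_k\times D_1$ to $\mathcal Y_k$. It converges with all derivatives to the map $R$ defined by $\psi_\sigma$, and $R(0,0;z)=0$.

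For $\sigma=0$ the linearisation of $R$ at $(a,v)=0$ is
\[
(a,v)\longmapsto\Bigl(-\Re a,\ \Im\frac v{2i\mu}-\Im(z\bar\mu)\,\Im a\Bigr).
\]
This triangular operator is an isomorphism $\mathcal X_k\to\mathcal Y_k$. Indeed, an even real function is the real part of a unique even holomorphic $a$ with $\Im a(0)=0$. An odd real function is the imaginary part of a unique odd holomorphic function, and $v/(2i\mu)$ ranges over all of these.

For small $\sigma$ the linearisation is therefore invertible for $k=1$ and all $z\in D_1$. By elliptic regularity for totally real boundary conditions, it is invertible for every $k\ge1$. The implicit function theorem gives, for large $j$, a unique small solution $(a_j,v_j)$. It is smooth in $\mu$ by boundary regularity for holomorphic discs. Applying the implicit function theorem at this solution in each $\mathcal X_k$ shows that it is smooth on $Z_1$. Since $R_j\to R$ for every $k$, we have $(a_j,v_j)\to0$ in $C^\infty(Z_1)$. This proves (1) and (2).

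\smallskip
\emph{Part 2: recovery of the metric.} Let $V$ be a real tangent vector to $D_1$. On $\T$,
\[
(\beta_j^*\Upsilon)(\partial_\theta,V)
=-\frac{i\mu}2\,\frac{\partial_\mu\xi_j\,V(w_j)-\partial_\mu w_j\,V(\xi_j)}{\xi_j^2}.
\]
The right-hand side is odd and meromorphic in the disc, and its only possible pole is a simple one at $\mu=0$. It is real on $\T$, because $G(\psi_j)$ is Lagrangian. Hence it equals
\begin{equation}\label{eq:residue}
-\frac i2\bigl(\eta_j(V)\mu^{-1}-\overline{\eta_j(V)}\,\mu\bigr),\qquad
\eta_j=\frac{d\,w_j(z,0)}{\partial_\mu\xi_j(z,0)} .
\end{equation}
The same computation for $\beta$, compared with \eqref{eq:alpha} and \eqref{eq:darboux}, gives $dw(z,0)/\partial_\mu\xi(z,0)=e^\sigma dz$. By the normalisation of $a_j$ and $v_j$,
\[
\eta_j=e^{\sigma_j}dz,\qquad\sigma_j:=\sigma-a_j(z,0).
\]
Here $\sigma_j$ is real and $\sigma_j\to\sigma$.

Now \eqref{eq:residue} says that the closed form $\beta_j^*\Upsilon-d\alpha_j$ on $S_1$ is annihilated by $\partial_\theta$. It is therefore the pull-back of a form on $D_1$. It also changes sign under $\mu\mapsto-\mu$, so it is zero. This proves (3).
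\end{proof}

\section{Lagrangian surfaces on which a polynomial is real}

A \emph{Laurent polynomial} on $Y$ is a polynomial in $e^{iq},e^{-iq},p$, or equivalently in $\xi,\xi^{-1},w$.

\begin{theorem}\label{thm:real}
Let $\psi$ be a smooth real odd function on $A_4$ whose Hessian has operator norm less than $\frac14$. There are smooth real odd functions $\psi_j\to\psi$ on $A_{3/2}$ and odd Laurent polynomials $F_j$ such that the restriction of $F_j$ to $G(\psi_j)$ is real and has no critical points.
\end{theorem}

\subsection{An approximation lemma}
The proof of the following lemma uses the Gaussian kernel of Baouendi and Treves \cite{BT}.

\begin{lemma}\label{lem:runge}
Let $\psi$ be as in Theorem~\ref{thm:real}, and let $f$ be holomorphic near $G(\psi)$. Then $f$ is a uniform limit of Laurent polynomials on a neighbourhood in $Y$ of the part of $G(\psi)$ over $A_{7/2}$.
\end{lemma}

\begin{proof}
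Lift $G(\psi)$ to the graph $\tilde G\subset\C^2$ of $\varphi$ over $\R\times[-4,4]$. Choose cut-off functions $\kappa_0,\kappa_1\in C_c^\infty(-4,4)$ with $\kappa_1=1$ on $[-3.6,3.6]$ and $\kappa_0=1$ near the support of $\kappa_1$. For $x\in\C^2$ write $x^2=x_1^2+x_2^2$, and put
\[
f_\tau(x)=\frac\tau\pi\int_{\tilde G}e^{-\tau(x-y)^2}\kappa_0(\Re y_2)f(y)\,dy_1\wedge dy_2 .
\]
This function is entire and $2\pi$-periodic in $x_1$. So it is a locally uniform limit of Laurent polynomials.

Let $x=u^0+i\varphi(u^0)+iv$, with $|u^0_2|\le3.6$ and $v\in\R^2$ small. By Stokes' theorem we may replace $\tilde G$ by the graph of $\tilde\varphi=\varphi+\kappa_1(u_2)v$, since the integrand is holomorphic where the contour moves and decays rapidly in $u_1$. The new graph passes through $x$ and satisfies $\|D\tilde\varphi\|\le\frac12$. On it, therefore,
\[
\Re(x-y)^2\ge\tfrac34|u-u^0|^2,\qquad u=\Re y .
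\]
Substitute $u=u^0+\tau^{-1/2}r$, and put $M=\mathrm{Id}+iD\tilde\varphi(u^0)$. As $\tau\to\infty$, this bound gives, uniformly in $x$,
\[
f_\tau(x)\to\frac{f(x)}\pi\int_{\R^2}e^{-(Mr)^2}\det M\,dr=f(x).
\]
The last equality is clear for real $M$ near the identity, and it extends by analyticity to $\|M-\mathrm{Id}\|<2^{-1/2}$, where the integral converges.
\end{proof}

\subsection{The Hamilton--Jacobi equation}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
\emph{Part 1: adapted coordinates.} Real odd polynomials in $\cos u_1,\sin u_1,u_2$ are dense among smooth real odd functions. By a diagonal argument we may assume that $\psi$ is such a polynomial. On $G=G(\psi)$ we have
\[
\Upsilon=\rho\,du_1\wedge du_2,\qquad\rho=1-\det D\varphi .
\]
The function $\rho$ is $\iota$-invariant and $|\rho-1|<\frac1{16}$. Put
\begin{equation}\label{eq:QP}
Q=u_1,\qquad P=\int_0^{u_2}\rho(u_1,r)\,dr+5\sin u_1 .
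\end{equation}
Since $G$ is real analytic and totally real, these functions extend to holomorphic coordinates near $G$, with $Q$ taken modulo $2\pi$. In these coordinates $G$ is given by $\Im Q=\Im P=0$, and by analytic continuation
\[
\Upsilon=dQ\wedge dP,\qquad\iota(Q,P)=(Q+\pi,-P).
\]
Write $s=\Re Q$ and $y=\Re P$, and consider the bands
\[
B_r=\{(s,y):|y-5\sin s|\le r\}\subset G .
\]
The interior of $B_2$ contains the part of $G$ over $A_{3/2}$, and $B_3$ lies over $A_{7/2}$. The term $5\sin u_1$ in \eqref{eq:QP} ensures that no level curve of $P$ in these bands is closed. This is what will free us from period conditions.

\smallskip
\emph{Part 2: choice of the polynomials.} By Lemma~\ref{lem:runge} there are Laurent polynomials $F_j$ converging uniformly to $P$ on a fixed neighbourhood of $B_3$ in $Y$. Replacing $F_j$ by $\frac12(F_j-F_j\circ\iota)$, we may assume that they are odd. By Cauchy's estimates the convergence is $C^\infty$ on a smaller neighbourhood.

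By the implicit function theorem there is $\varepsilon>0$, independent of $j$, such that for $(s,y)\in B_3$ and $|\Im Q|,|\Im P|\le\varepsilon$ the equation $\Im F_j=0$ takes the form
\[
\Im P=e_j(s,y,\Im Q).
\]
Here $e_j\to0$ and $e_j(s+\pi,-y,\cdot)=-e_j(s,y,\cdot)$.

For every real function $\chi(s,y)$ with small gradient, the surface
\begin{equation}\label{eq:newgraph}
Q=s+i\chi_y,\qquad P=y-i\chi_s
\end{equation}
is Lagrangian. The polynomial $F_j$ is real on it if and only if
\begin{equation}\label{eq:HJ}
\chi_s+e_j(s,y,\chi_y)=0 .
\end{equation}
We need odd solutions of \eqref{eq:HJ} on $B_2$ which tend to $0$.

\smallskip
\emph{Part 3: solution of the equation.} Multiply $e_j$ by a fixed $\iota$-invariant cut-off function equal to $1$ near $B_2\times\{0\}$. Then $e_j$ is defined for all real arguments, is periodic in $s$, has fixed compact support in the other two variables, and still tends to $0$. Equation \eqref{eq:HJ} is unchanged for small solutions on $B_2$. If $\chi$ is a solution, so is $-\chi\circ\iota$.

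We treat $s$ as time. Consider compactly supported initial data tending to $0$. For large $j$ the method of characteristics gives a smooth solution on any fixed bounded interval of $s$. These solutions tend to $0$, and the variation of $y$ along their characteristics tends to $0$ as well.

Let $\chi^+$ be the solution on $[-\pi,2\pi]\times\R$ with $\chi^+(\frac\pi2,\cdot)=0$, and put
\[
\chi^-(s,y)=-\chi^+(s+\pi,-y).
\]
Choose a smooth function $\kappa$ with $\kappa(y)=1$ for $y\ge1$ and $\kappa(y)=0$ for $y\le-1$. Let $\chi^0$ be the solution on $[-\frac\pi2,\frac\pi2]\times\R$ with
\[
\chi^0(0,y)=\kappa(y)\chi^+(0,y)+(1-\kappa(y))\chi^-(0,y).
\]
For large $j$, uniqueness along characteristics gives
\begin{equation}\label{eq:match}
\chi^0=\chi^+\ \text{ for }y>2,\qquad\chi^0=\chi^-\ \text{ for }y<-2 .
\end{equation}

The band $B_2$ is covered by four relatively open sets. The set $U^+=B_2\cap\{y>2\}$ lies in $0<s<\pi$, and $U^-=\iota U^+$ lies in $-\pi<s<0$. The set $B_2\cap\{|y|<3\}$ avoids $s=\pm\frac\pi2$, so it is the disjoint union of its part $U^0$ in $|s|<\frac\pi2$ and of $\iota U^0$. Define
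\[
\chi=\chi^\pm\ \text{ on }U^\pm,\qquad\chi=\chi^0\ \text{ on }U^0,\qquad\chi=-\chi^0\circ\iota\ \text{ on }\iota U^0 .
\]
These definitions agree on $U^0\cap U^\pm$ by \eqref{eq:match}. Applying $\iota$ shows that they agree on $\iota U^0\cap U^\mp$. We obtain smooth odd solutions $\chi=\chi_j$ of \eqref{eq:HJ} on $B_2$, with $\chi_j\to0$.

\smallskip
\emph{Part 4: conclusion.} The surfaces \eqref{eq:newgraph} defined by $\chi_j$ are Lagrangian and $\iota$-invariant, and they converge to $B_2\subset G$. By Subsection~\ref{ss:graph}, their parts over $A_{3/2}$ are graphs $G(\psi_j)$ with $\psi_j\to\psi$. The restriction of $F_j$ to $G(\psi_j)$ is real. In the coordinates $(s,y)$ it tends to $y$, so it has no critical points for large $j$.
\end{proof}

\section{Polynomially integrable metrics are locally dense}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma$ be small. Apply Theorem~\ref{thm:real} to $\psi_\sigma$, and then Theorem~\ref{thm:discs} to the resulting sequence $\psi_j$. We obtain odd Laurent polynomials $F_j$, maps $\beta_j$ and functions $\sigma_j\to\sigma$. Put
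\[
f_j=F_j\circ\beta_j\qquad\text{on }S_1 .
\]

The form $d\alpha_j$ is nowhere zero and is the pull-back of a $2$-form under $\beta_j:S_1\to G(\psi_j)$. Hence this map is a submersion, and the kernel of its differential is the kernel of $d\alpha_j$. That kernel is spanned by the geodesic vector field of $g_j=e^{2\sigma_j}|dz|^2$. Therefore $f_j$ is a real odd first integral without critical points on $S_1$.

Since $\xi_j/\mu$ has no zeros, $f_j(z,\cdot)$ extends meromorphically to the disc. Its only possible pole is at $\mu=0$, and the order of this pole is bounded independently of $z$. Thus the Fourier coefficients of $f_j$ vanish below some index. As $f_j$ is real and odd, there is an odd number $d$ such that
\[
f_j=\Re\sum_{k=1,3,\dots,d}c_k(z)\mu^k,\qquad c_k\in C^\infty(D_1).
\]
This is the restriction to unit vectors of
\[
\Re\sum_{k=1,3,\dots,d}c_k(z)\,(e^{\sigma_j}\dot z)^k\,\bigl(e^{2\sigma_j}|\dot z|^2\bigr)^{(d-k)/2},
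\]
which is a homogeneous polynomial of degree $d$ in the velocities, hence in the momenta. By homogeneity it is a first integral on the whole cotangent bundle, and it has no critical points on any positive energy level. Its differential is therefore independent of that of the Hamiltonian at every non-zero covector.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Write $g=e^{2\sigma}|dz|^2$ in an isothermal coordinate centred at the point. Under $z\mapsto\varepsilon z$, the metric pulls back to a constant multiple of $e^{2\sigma_\varepsilon}|dz|^2$, where $\sigma_\varepsilon(z)=\sigma(\varepsilon z)-\sigma(0)$. Since $\sigma_\varepsilon\to0$ in $C^\infty(D_1)$, we can fix $\varepsilon>0$ with $\sigma_\varepsilon\in\mathcal U$ and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potential}]
After rescaling, the disc is $D_1$. For large $E$ the function $\sigma=\frac12\log(1-V/E)$ belongs to $\mathcal U$. Put $V_j=E(1-e^{2\sigma_j})$, so that $V_j\to V$. The regular level $\frac12|\mathbf p|^2+V_j=E$ coincides with the level $\frac12e^{-2\sigma_j}|\mathbf p|^2=E$ of the geodesic Hamiltonian. The two flows have the same orbits on it, so the integral of Theorem~\ref{thm:main} has the required properties.
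\end{proof}

\section{Conclusions}
Near the Euclidean metric on a disc, the polynomially integrable metrics are meagre by \cite{KM}, and by Theorem~\ref{thm:main} they approximate every metric. In particular, there is no local obstruction to polynomial integrability in dimension two which covers all degrees at once and is stable under smooth perturbations. The domain does not shrink with the degree because the polynomial enters only through the single equation \eqref{eq:HJ}, whose coefficient tends to zero.

Three questions are not settled here.
\begin{itemize}
\item The gluing in Theorem~\ref{thm:real} produces smooth metrics. We do not know whether they can be chosen real analytic.
\item We do not know whether Theorem~\ref{thm:main} holds for every simple metric on the disc.
\item The argument uses that the unit sphere of a tangent plane bounds a holomorphic disc. It gives no information on the density problem in dimension three or more.
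\end{itemize}

\end{document}
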